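\documentclass{amsart}
\usepackage{amssymb,enumerate}

\title{Contact approximations of foliations and geodesibility in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{mythm}{Theorem}
\renewcommand{\themythm}{\Alph{mythm}}
\newtheorem*{corintro}{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Sph{\mathrm{S}}
\def\F{\mathcal{F}}
\def\eps{\varepsilon}
\newcommand{\step}[1]{\par\medskip\noindent\textsc{Step #1}\par\noindent}

\begin{document}

\begin{abstract}
We prove that, on a closed manifold of dimension at least five, the isotopy
class of any contact structure is $C^0$--dense in its homotopy class of
hyperplane fields. We also prove that a cooriented codimension one foliation
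of such a manifold is a $C^1$--limit of contact structures if and only if its
tangent bundle admits a symplectic form. This extends the Eliashberg--Thurston
approximation theorem to all higher dimensions, with no exceptional case.
As applications, we describe the contact structures transverse to a given
vector field and we characterize the geodesible ones.
\end{abstract}

\maketitle

\section*{Introduction}

A hyperplane field is a contact structure when its first derivatives satisfy a
non-degeneracy condition. On closed 3--manifolds, the mere position of the
planes nevertheless says a great deal about such a structure. V~Colin proved
in \cite{Colin} that a contact structure is isotopic to all those which are
sufficiently $C^0$--close to it. Y~Eliashberg and W~Thurston proved in
\cite{ET} that every cooriented $C^2$ foliation of an oriented manifold, except
the foliation of $\Sph^2\times\Sph^1$ by spheres, is a $C^0$--limit of contact
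structures, and that these are tight when the foliation is taut. According to
T~Vogel \cite{Vogel}, the foliation usually determines them up to isotopy.

A third instance of this rigidity comes from Riemannian geometry. Call a
hyperplane field \emph{geodesible} if, for some metric, it contains all the
velocity vectors of a geodesic as soon as it contains one of them. P~Massot
showed in \cite{Massot} that geodesible contact structures on closed
3--manifolds are universally tight and symplectically fillable, and he
classified almost all of them. Apart from examples on torus bundles, they are
the contact structures transverse to Seifert fibrations, and their existence
is governed by inequalities of Milnor--Wood type.

This paper determines what becomes of these results in higher dimensions. The
approximation theorem survives, in a finer topology and without exception,
whereas the rigidity statements give way to $h$--principles. All objects below
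are smooth and all hyperplane fields are cooriented. In this introduction, $V$
is a closed connected manifold of dimension $2n+1\ge5$.

\begin{mythm}[Section \ref{S:twist}]\label{thm:dense}
Let $\alpha$ be a contact form on $V$ and let $\beta$ be a $1$--form homotopic
to $\alpha$ among non-singular $1$--forms. There is an arbitrarily
$C^0$--small isotopy $\varphi_t$, $t\in[0,1)$, such that $\varphi_t^*\alpha$
converges uniformly to $\beta$ as $t$ goes to $1$. Given $\theta<1/2$, one can
require convergence in the H\"older norm $C^\theta$.

In particular, the $C^0$--closure of the isotopy class of a contact structure
is its whole homotopy class of hyperplane fields.
\end{mythm}

No overtwistedness assumption is made here. The standard contact structure on
$\Sph^5$, for example, is a $C^0$--limit of overtwisted ones, and every
positive overtwisted contact structure on $\Sph^5$ is a $C^0$--limit of
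standard ones. So Colin's theorem fails as badly as homotopy theory allows.

By a symplectic form on a vector bundle we mean a field of non-degenerate
alternating forms on its fibers, with no closedness condition. M~S~Borman,
Y~Eliashberg and E~Murphy proved in \cite{BEM} that a hyperplane field which
carries one is homotopic to a contact structure. Refining a theorem of
W~Thurston \cite{Thurston}, G~Meigniez proved in \cite{Meigniez} that every
hyperplane field on $V$ is homotopic to a foliation whose leaves are all
dense. Theorem~\ref{thm:dense} therefore has the following consequence.

\begin{corintro}
A hyperplane field on $V$ is a $C^0$--limit of contact structures if and only
if it admits a symplectic form. Every contact structure on $V$ converges
uniformly, along an isotopy, to a foliation whose leaves are all dense.
\end{corintro}

The first assertion is false in the $C^1$ topology, where the sign of
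$\alpha\wedge(d\alpha)^n$ passes to the limit. This obstruction vanishes for
foliations, and our second result says that they meet no other one.

\begin{mythm}[Section \ref{S:foliations}]\label{thm:foliations}
A codimension one foliation $\F$ of $V$ is a $C^1$--limit of contact
structures if and only if the bundle $T\F$ admits a symplectic form $\omega$.
For any such $\omega$, the approximating structures can be chosen overtwisted
and homotopic to $(T\F,\omega)$ as almost contact structures.
\end{mythm}

Earlier approximation results in higher dimensions concern special
situations. S~Altschuler and L~Wu treated conductive confoliations in
\cite{AW}, and A~Mori constructed contact structures on $\Sph^5$ converging to
foliations in \cite{Mori}. The closest result is due to M~Bertelson and
G~Meigniez \cite{BM}. Building on \cite{BEM} and \cite{EM}, they obtain linear
deformations of foliations into contact structures under hypotheses involving
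the linear holonomy. Their conclusion is stronger than ours when it applies.
Theorem~\ref{thm:foliations} needs no holonomy: it covers the product
foliations of $\Sph^2\times\Sph^2\times\Sph^1$ and $\Sph^6\times\Sph^1$, the
natural analogues of the three-dimensional exception. It also shows that no
property of $\F$ forces all $C^1$--close contact structures to be tight.
Rigidity results for higher dimensional confoliations, for which we refer to
\cite{MNW,GY}, thus have to take the conformal symplectic structures into
account.

We now turn to transversality. A contact structure $\ker\alpha$ is said to be
transverse to a vector field $X$ if $\alpha(X)>0$. In this case $d\alpha$
defines a symplectic form on $\ker\alpha\simeq TV/\R X$.

\begin{mythm}[Section \ref{S:transverse}]\label{thm:transverse}
Let $X$ be a non-singular vector field on $V$.
\begin{enumerate}[a)]
\item A contact structure is isotopic to one which is transverse to $X$ if and
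only if its Reeb fields are homotopic to $X$ among non-singular vector fields.
\item The space of contact structures transverse to $X$ is weakly homotopy
equivalent to the homotopy fiber, over a hyperplane field transverse to $X$,
of the inclusion of contact structures into hyperplane fields.
\item Overtwisted contact structures transverse to $X$, up to homotopy among
transverse contact structures, are in bijection with homotopy classes of
symplectic forms on $TV/\R X$.
\end{enumerate}
\end{mythm}

For instance, every oriented circle bundle over a closed almost complex
manifold of real dimension at least four carries a transverse contact
structure. The restrictions found in dimension three by E~Giroux
\cite{Giroux} for circle bundles, and by P~Lisca and G~Mati\'c \cite{LM} for
Seifert manifolds, have no analogue.

A non-singular vector field $X$ is called \emph{Riemannian} if its flow
preserves a Euclidean metric on $TV/\R X$. Generators of locally free circle
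actions are examples.

\begin{mythm}[Section \ref{S:geodesible}]\label{thm:geodesible}
A contact structure on $V$ is geodesible if and only if its Reeb fields are
homotopic, among non-singular vector fields, to a Riemannian one.

Every contact structure on $\Sph^{2n+1}$, $n\ge2$, is geodesible. After an
isotopy, the corresponding metric can be chosen arbitrarily $C^0$--close to
the round one.
\end{mythm}

The proofs rest on one construction, a variant of the twist of J~Nash
\cite{Nash}. Fast small loops tangent to a contact structure produce a drift
in the transverse direction. This is the mechanism of Legendrian approximation
of curves, and twists of this kind have been used to construct maps inducing
prescribed forms or Carnot--Carath\'eodory metrics, see \cite[3.4]{Gromov} and
\cite{DAmbra}. Our observation is that, from dimension five on, the loops fit
inside the level sets of their own phase, so that the twist is a
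diffeomorphism. Moreover, its error term has small derivatives along those
level sets. For Theorem~\ref{thm:foliations}, this second property controls
the derivative transverse to the leaves, and the derivatives along the leaves
are then made small by a rescaling.

The proofs of Theorems~\ref{thm:dense}, \ref{thm:transverse}~a), b) and
\ref{thm:geodesible} use only classical differential topology. Those of
Theorems~\ref{thm:foliations} and \ref{thm:transverse}~c) also use the results
of \cite{BEM}, which are stated in Section~\ref{S:almost}.

\section{Twisting contact forms}\label{S:twist}

We first show how a diffeomorphism can add a term $\nu\,dx$ to a contact form,
up to a small error. Theorem~\ref{thm:dense} then follows by cutting a
homotopy into such terms. Parameter spaces are compact manifolds, possibly
with corners, and families are smooth.

\subsection{The twist}

\begin{lem}\label{lem:twist}
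Let $U$ be an open subset of $\R^{2n+1}$, $n\ge2$, let $x$ be one of the
coordinate functions, $P$ a parameter space and $O$ an open subset of
$U\times P$. Let $\alpha_p$ be a family of contact forms and $\nu_p$ a family
of functions on $U$. Assume that the support of $(u,p)\mapsto\nu_p(u)$ is a
compact subset of $O$ on which $\alpha_p\wedge dx$ does not vanish.

Then there is $\eps_0>0$ such that, for $0<\eps\le\eps_0$, there is a family
$\varphi_p$ of diffeomorphisms of $U$, moving points by $O(\eps)$, with
\begin{equation}\label{eq:twist}
\varphi_p^*\alpha_p=\alpha_p+\nu_p\,dx+\eps\,E(u,p,x/\eps^2,\eps).
\end{equation}
Here $E$ is a smooth map from $U\times P\times\R/2\pi\Z\times[0,\eps_0]$ to
$(\R^{2n+1})^*$. Outside a compact subset of $O$ independent of $\eps$, one
has $\varphi_p(u)=u$ and $E=0$.
\end{lem}

\begin{proof}
We omit $p$ from the notation and shrink $O$ so that $\alpha\wedge dx\neq0$ on
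$O$. There is then a vector field $T$ over $O$ with $\alpha(T)=1$ and
$dx(T)=0$. The bundle $H=\ker\alpha\cap\ker dx$ has corank one in the
symplectic bundle $\ker\alpha$, so the restriction of $d\alpha$ to $H$ has rank
$2n-2>0$. This is the only place where the dimension matters.

Cover the support of $\nu$ by open subsets $O_1,\dots,O_r$ of $O$ over which
$H$ has sections $a_j,b_j$ with $d\alpha(a_j,b_j)=1$. Choose functions
$\chi_j$ with compact support in $O_j$ such that $\sum\chi_j^2=1$ on the
support of $\nu$. The sections $A_j=\chi_ja_j$ and $B_j=\nu\chi_jb_j$ of $H$
satisfy $\sum d\alpha(A_j,B_j)=\nu$. For $s\in\R/2\pi\Z$, set
\[
Y(u,s)=\sum_{j=1}^r\Bigl(\cos(js)\,A_j(u)+\frac2j\sin(js)\,B_j(u)\Bigr).
\]
A prime will denote the derivative in $s$, and $D_v$ the derivative in the
direction $v\in\R^{2n+1}$ with $s$ fixed. Recall that
$d\alpha(v,w)=(D_v\alpha)(w)-(D_w\alpha)(v)$. By orthogonality of the
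trigonometric functions, the mean value in $s$ of $q=(D_Y\alpha)(Y')$ is
\[
\sum_j\bigl((D_{A_j}\alpha)(B_j)-(D_{B_j}\alpha)(A_j)\bigr)=\nu .
\]
Hence the vector field
\[
Z(u,s)=\Bigl(\int_0^s\bigl(\nu(u)-q(u,\sigma)\bigr)\,d\sigma\Bigr)\,T(u)
\]
is periodic in $s$. Both $Y$ and $Z$ lie in $\ker dx$ and vanish outside a
compact subset of $O$. Extend them by zero and define
\[
\varphi(u)=u+\eps\,Y(u,x/\eps^2)+\eps^2Z(u,x/\eps^2).
\]

The map $\varphi$ preserves each hyperplane $\{x=c\}$. On such a hyperplane
the phase $s=c/\eps^2$ is constant, so $\varphi$ differs there from the
identity by a map whose $C^1$ norm is $O(\eps)$, uniformly in $c$ and $p$. For
small $\eps$ it is therefore a diffeomorphism of each hyperplane, hence of
$\R^{2n+1}$. It fixes the complement of $U$ pointwise, so it preserves $U$.

With $s=x/\eps^2$, we have
\begin{align*}
d\varphi_u(v)&=v+\eps D_vY+\eps^2D_vZ+dx(v)\bigl(\eps^{-1}Y'+Z'\bigr),\\
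\alpha_{\varphi(u)}&=\alpha_u+\eps D_Y\alpha+\eps^2R(u,s,\eps),
\end{align*}
where $R$ is smooth by Taylor's formula. Consequently
\[
\varphi^*\alpha=\alpha+\bigl(\eps^{-1}\alpha(Y')+\alpha(Z')+q\bigr)\,dx
+\eps E(u,s,\eps)
\]
with $E$ smooth and zero outside the supports of $Y$ and $Z$. Since $Y'$ lies
in $H$ we have $\alpha(Y')=0$, and $\alpha(Z')=\nu-q$ by definition of $Z$.
This is \eqref{eq:twist}.
\end{proof}

\begin{rem}\label{rem:error}
The error term in \eqref{eq:twist} is $O(\eps)$ and its first derivatives in
$u$ are $O(\eps^{-1})$. Its $C^\theta$ norm is thus $O(\eps^{1-2\theta})$,
which goes to zero if $\theta<1/2$. Its derivatives with respect to the
coordinates other than $x$ are $O(\eps)$.
\end{rem}

\subsection{Lifting homotopies}

In the next statement, $V$ need not be compact. We fix a Riemannian metric on
$V$ and a H\"older norm $\|\cdot\|_\theta$ on compactly supported $1$--forms
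which dominates the uniform norm.

\begin{thm}\label{thm:lift}
Let $V$ be a manifold of dimension $2n+1\ge5$ and let $\beta_{p,t}$,
$(p,t)\in P\times[0,1]$, be a family of non-singular $1$--forms such that each
$\alpha_p=\beta_{p,0}$ is a contact form. Assume that $\beta_{p,t}=\alpha_p$
outside a compact set $S\subset V\times P$, and everywhere for $t\le t_0$,
where $t_0>0$. Let $O$ be an open neighborhood of $S$, let $\theta<1/2$ and
$\eta>0$.

Then there is a family $\varphi_{p,t}$ of diffeomorphisms of $V$, moving
points by less than $\eta$, equal to the identity for small $t$ and outside a
compact subset of $O$, such that
\[
\|\varphi_{p,t}^*\alpha_p-\beta_{p,t}\|_\theta<\eta\qquad\text{for all }(p,t).
\]
\end{thm}

\begin{proof}
For each $(v,p,t)$, there are coordinates near $v$ none of whose differentials
is proportional to $\beta_{p,t}$ at $v$. By compactness, we get a number
$c>0$, finitely many charts $(U_i;x^i_1,\dots,x^i_{2n+1})$ and functions
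$\chi_i$ with compact support in $U_i\times P\times[0,1]$ such that
$\sum\chi_i=1$ on $S\times[0,1]$ and
\begin{equation}\label{eq:angle}
\operatorname{dist}\bigl(\beta_{p,t}(v),\R\,dx^i_j\bigr)\ge c
\qquad\text{for all $j$ and all }(v,p,t)\in\operatorname{supp}\chi_i.
\end{equation}

Let $N$ be a large integer and set $\beta^k_{p,t}=\beta_{p,kt/N}$ for
$0\le k\le N$. For $k<N$, define functions $\nu_{kij}$ of $(v,p,t)$ by
\[
\chi_i(v,p,kt/N)\,\bigl(\beta^{k+1}_{p,t}-\beta^k_{p,t}\bigr)
=\sum_j\nu_{kij}\,dx^i_j .
\]
They are $O(1/N)$, they are supported in $S\times[t_0,1]$, and
$\beta=\alpha+\sum\nu_{kij}\,dx^i_j$. Order the terms of this sum
lexicographically and let $\gamma^0=\alpha,\gamma^1,\dots,\gamma^M=\beta$ be
the partial sums. The number of terms with a given $k$ does not depend on $N$.
So we can fix $N$ such that the partial sum which precedes any term
$\nu_{kij}\,dx^i_j$ is within $c/2$ of $\beta^k$. Set
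$\delta=\min(c/2,\eta)/(M+1)$.

We construct families of contact forms $\alpha^l$ with
$\|\alpha^l-\gamma^l\|_\theta\le l\delta$, starting with $\alpha^0=\alpha$.
Suppose $\alpha^l$ is given and $\gamma^{l+1}-\gamma^l=\nu_{kij}\,dx^i_j$.
Then $|\alpha^l-\beta^k|<c$, so \eqref{eq:angle} shows that
$\alpha^l\wedge dx^i_j\ne0$ on the support of $\nu_{kij}$. We apply
Lemma~\ref{lem:twist} to $\alpha^l$ in the chart $U_i$, with parameter space
$P\times[0,1]$ and supports in $O\times(t_0/2,1]$. By Remark~\ref{rem:error},
a small enough $\eps$ gives a family of diffeomorphisms $\varphi^{l+1}$, moving
points by less than $\delta$, such that
$\alpha^{l+1}=(\varphi^{l+1})^*\alpha^l$ is within $(l+1)\delta$ of
$\gamma^{l+1}$. The family $\varphi=\varphi^1\circ\dots\circ\varphi^M$ has the
required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Choose positive numbers $\eta_k<\min|\beta|$ whose sum is as small as we wish.
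Theorem~\ref{thm:lift}, applied to a path from $\alpha$ to $\beta$ which is
constant near its origin, gives an isotopy which takes $\alpha$ to a contact
form $\alpha_1$ with $\|\alpha_1-\beta\|_\theta<\eta_1$. The segment from
$\alpha_1$ to $\beta$ consists of non-singular forms. So we can apply the
theorem again, along this segment and with $\eta=\eta_2$, and so on. For
$k\ge2$, the $k$--th isotopy moves points by less than $\eta_k$ and the
corresponding forms stay within $\eta_{k-1}+\eta_k$ of $\beta$. It remains to
perform these isotopies one after the other during the time interval $[0,1)$.

The last assertion follows because homotopy classes of hyperplane fields are
$C^0$--closed.
\end{proof}

\begin{rem}
Some bound on $\theta$ is necessary. For $\theta>n/(n+1)$, the distribution
$\alpha\wedge(d\alpha)^n$ depends continuously on $\alpha\in C^\theta$, by the
estimates on Jacobians of \cite{BN,Zust}. Its sign then passes to the limit.
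We do not know the critical exponent.
\end{rem}

\section{Almost contact forms}\label{S:almost}

Here we record what we need from \cite{BEM} and combine it with
Theorem~\ref{thm:lift}.

\begin{defn}
An \emph{almost contact form} is a pair $(\beta,\omega)$ where $\beta$ is a
non-singular $1$--form and $\omega$ is a symplectic form on $\ker\beta$. It is
\emph{genuine} where $\omega=d\beta|_{\ker\beta}$. An almost contact structure
is such a pair up to multiplication of $\beta$ and $\omega$ by positive
functions.
\end{defn}

An overtwisted disk is a piecewise smooth $2n$--disk equipped with a specific
germ of contact structure, defined in \cite{BEM}. It has arbitrarily small
neighborhoods which are balls. A contact structure is overtwisted if it
contains such a disk.

\begin{thm}[Borman--Eliashberg--Murphy {\cite[Theorems 1.1 and 1.2]{BEM}}]
\label{thm:BEM}\leavevmode
\begin{enumerate}[a)]
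\item On any manifold, an almost contact form which is genuine near a closed
set $A$ is homotopic to a genuine one, by a homotopy which is constant near
$A$.
\item On a closed connected manifold, two overtwisted contact structures which
are homotopic as almost contact structures are homotopic as contact
structures. If $D$ is an overtwisted disk of $\xi$, the inclusion of the space
of contact structures equal to $\xi$ near $D$ into the space of almost contact
structures equal to $\xi$ near $D$ is a weak homotopy equivalence.
\end{enumerate}
\end{thm}

The homotopy in a) comes with no control on the hyperplane field. From
dimension five on, this control can be recovered afterwards.

\begin{prop}\label{prop:close}
Let $V$ be a manifold of dimension $2n+1\ge5$, $K\subset V$ a compact set and
$\eta>0$. Let $(\beta,\omega)$ be an almost contact form which is genuine near
a closed set $A$. On a neighborhood of $K$, there are a contact form $\alpha$
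with $|\alpha-\beta|<\eta$ and a path of almost contact forms
\[
\bigl((1-t)\beta+t\alpha,\ \omega_t\bigr),\qquad t\in[0,1],
\]
from $(\beta,\omega)$ to $(\alpha,d\alpha)$, constant near $A$. If $A$ is
empty, one can require $\alpha$ to have an overtwisted disk in a given
non-empty open set $W\subset K$.
\end{prop}

\begin{proof}
Theorem~\ref{thm:BEM}~a) gives a path $(\beta_t,\sigma_t)$ from
$(\beta,\omega)$ to a genuine form, constant near $A$ and for $t$ near $1$. If
$A$ is empty, we begin this path by making the form genuine and overtwisted on
a ball in $W$, and we apply the theorem relative to this ball. This is possible
because all almost contact forms which define the same orientation of a ball
are homotopic.

Let $\chi\colon V\to[0,1]$ have compact support and be equal to $1$ on a
neighborhood $U$ of $K$. The path of $1$--forms
$v\mapsto\beta_{1-t\chi(v)}(v)$ starts at the contact form $\beta_1$. It is
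constant for small $t$ and outside a compact set disjoint from $A$.
Theorem~\ref{thm:lift} gives contact forms $\alpha_t=\varphi_t^*\beta_1$, equal
to $\beta$ near $A$, such that
\[
|\alpha_t-\beta_{1-t}|<\min\bigl(\eta,|\beta_{1-t}|\bigr)\quad\text{on }U.
\]
Set $\alpha=\alpha_1$. Since $\varphi_1$ is as close to the identity as we
wish, the overtwisted disk, if any, stays in $W$.

On $U$, the path $(\beta_t,\sigma_t)$ followed by $(\alpha_t,d\alpha_t)$ joins
$(\beta,\omega)$ to $(\alpha,d\alpha)$. Its underlying path of non-singular
$1$--forms is homotopic to the segment from $\beta$ to $\alpha$, with fixed
endpoints and relative to a neighborhood of $A$. Indeed, for $\tau$ decreasing
from $1$ to $0$, one follows $\beta_t$ up to $\beta_\tau$, then the segment to
$\alpha_{1-\tau}$, then $\alpha_t$ up to $\alpha_1$. A moving hyperplane in a
Euclidean space has a parallel transport, defined by orthogonal projection of
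derivatives, which is trivial when the hyperplane does not move. Transporting
the symplectic forms along this homotopy gives the forms $\omega_t$.
\end{proof}

\section{Approximation of foliations}\label{S:foliations}

The proof of Theorem~\ref{thm:foliations} has three parts. We solve an
extension problem on a cube, with control of one derivative. We make the
solution uniform by a compactness argument. We then apply it in boxes whose
width along the leaves is fixed and whose thickness goes to zero.

\subsection{Formal structures on a cube}

Let $(x,z)=(x_1,\dots,x_{2n},z)$ be the coordinates of $\R^{2n+1}$, $n\ge2$,
and set $Q_r=[-r,r]^{2n+1}$. A hyperplane field transverse to $\partial_z$ can
be written uniquely as $\ker(dz+\lambda)$ with
$\lambda=\sum\lambda_i(x,z)\,dx_i$. On this hyperplane field, $d(dz+\lambda)$
coincides with
\[
\Omega(\lambda)=d_x\lambda-\lambda\wedge\partial_z\lambda ,
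\]
where $d_x$ is the exterior derivative with $z$ fixed.

\begin{defn}
A \emph{formal structure} on $Q_3$ is a pair $(\lambda,\omega)$ where
$\lambda$ is as above and $\omega=\sum\omega_{ij}(x,z)\,dx_i\wedge dx_j$
satisfies $\omega^n\ne0$ everywhere. Its \emph{defect} is
$\omega-\Omega(\lambda)$.
\end{defn}

Formal structures are just the almost contact forms whose $1$--form takes the
value $1$ on $\partial_z$, and they are genuine where the defect vanishes. We
set
\[
\|\lambda\|_z=\sup\bigl(|\lambda|+|\partial_z\lambda|\bigr).
\]

\begin{lem}\label{lem:local}
Let $(\lambda,\omega)$ be a formal structure on $Q_3$ whose defect vanishes
near a closed set $A\subset Q_2$, and let $\eta>0$. There is a formal
structure $(\lambda',\omega')$ such that:
\begin{enumerate}[(i)]
\item it coincides with $(\lambda,\omega)$ outside $Q_2$, and $\omega'$ is
homotopic to $\omega$ among non-degenerate forms, relative to the complement
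of $Q_2$;
\item its defect vanishes on $Q_{3/2}\cup A$, and $\lambda'=\lambda$ on $A$;
\item $\|\lambda'-\lambda\|_z<\eta$.
\end{enumerate}
If $A$ is empty, one can require $\ker(dz+\lambda')$ to be overtwisted in the
interior of $Q_1$.
\end{lem}

\begin{proof}
Apply Proposition~\ref{prop:close} in the interior of $Q_3$ with $K=Q_2$, and
divide the resulting almost contact forms by the values of their $1$--forms on
$\partial_z$. On an open neighborhood $U$ of $Q_2$ we get a contact form
$dz+\mu$, with $\mu=\lambda$ near $A$, and a path of non-degenerate forms from
$\omega$ to $\Omega(\mu)$ which is constant near $A$. If $A$ is empty, we put
an overtwisted disk in the interior of $Q_1$.

At this stage nothing is known about $\partial_z\mu$. We correct it by twists
whose phases do not involve $z$. Let $\chi$ be a function with compact support
in $U$ which equals $1$ on $Q_2$, and let $\tau\colon[0,1]\to[0,1]$ vanish near
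$0$ and satisfy $\tau(1)=1$. For $i=1,\dots,2n$ in turn, apply
Lemma~\ref{lem:twist} to the current family of contact forms, starting from
the constant family $dz+\mu$, with
\[
x=x_i,\qquad \nu_t=\tau(t)\,\chi\,(\lambda_i-\mu_i),\qquad
O=(U\setminus A)\times(0,1].
\]
If the errors are small, all the forms we meet take values close to $1$ on
$\partial_z$. So they are nowhere proportional to $dx_i$ and the lemma does
apply. We obtain a path of contact forms
\[
\alpha_t=dz+\mu+\tau(t)\,\chi\,(\lambda-\mu)+r_t ,
\]
where $r_t$ is the sum of the $2n$ error terms. It vanishes near $A$ and for
$t=0$. By Remark~\ref{rem:error}, both $r_t$ and $\partial_zr_t$ are as small
as we wish. The twists are $C^0$--small, so the overtwisted disk, if any,
remains in the interior of $Q_1$.

Write $\alpha_t/\alpha_t(\partial_z)=dz+\mu_t$. On $Q_2$, the form
$\mu_1-\lambda$ and its derivative in $z$ are as small as we wish. Let
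$\omega_t$ be a smooth concatenation of the path from $\omega$ to
$\Omega(\mu)$ with the path $\Omega(\mu_t)$. Take a function $\kappa$ with
values in $[0,1]$, chosen before the twists, which is supported in the
interior of $Q_2$ and equals $1$ near $Q_{3/2}$. Then
\[
\lambda'=\lambda+\kappa\,(\mu_1-\lambda),\qquad
\omega'(u)=\omega_{\kappa(u)}(u)
\]
satisfy (i), (ii) and (iii).
\end{proof}

\subsection{Uniform extension}

A set of formal structures on $Q_3$ is called \emph{bounded} if, for each $k$,
its elements are bounded in the $C^k$ norm, and if $|\omega^n|$ has a positive
lower bound on it. By Ascoli's theorem, this means that it is relatively
compact in the space of formal structures with the $C^\infty$ topology. For
$0<\rho<1$, we denote by $A_\rho(\lambda,\omega)$ the closed set of points
$u\in Q_2$ such that the defect of $(\lambda,\omega)$ vanishes on the open ball
with center $u$ and radius $\rho$.

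\begin{lem}\label{lem:uniform}
Let $\mathcal B$ be a bounded set of formal structures, $0<\rho<1$ and
$\eta>0$. There is a bounded set $\mathcal B'$ such that, for every
$(\lambda,\omega)\in\mathcal B$, some $(\lambda',\omega')\in\mathcal B'$
satisfies conditions (i), (ii) and (iii) of Lemma~\ref{lem:local} with
$A=A_\rho(\lambda,\omega)$. If $\lambda=0$ for all elements of $\mathcal B$,
one can also require $\ker(dz+\lambda')$ to be overtwisted in the interior of
$Q_1$.
\end{lem}

\begin{proof}
We may assume that $\mathcal B$ is compact. It is then enough to prove the
lemma for a small closed neighborhood in $\mathcal B$ of a given element
$(\lambda_0,\omega_0)$. The defect $e_0$ of this element vanishes near
$A_0=A_{\rho/2}(\lambda_0,\omega_0)$. Let $(\lambda_0',\omega_0')$ be given by
Lemma~\ref{lem:local} for the set $A_0$, and let $e_0'$ be its defect.

We claim that $A_\rho(\lambda,\omega)\subset A_0$ when $(\lambda,\omega)$ is
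close enough to $(\lambda_0,\omega_0)$. Otherwise there are
$(\lambda_k,\omega_k)$ converging to $(\lambda_0,\omega_0)$ and points
$u_k\in A_\rho(\lambda_k,\omega_k)\setminus A_0$ converging to some $u$. Then
$e_0$ vanishes on the open ball with center $u$ and radius $\rho$. So
$u_k\in A_0$ for large $k$, a contradiction.

Fix a function $\chi$ equal to $0$ on $Q_{3/2}$ and to $1$ outside $Q_2$. For
$(\lambda,\omega)$ with defect $e$, set
\[
\lambda'=\lambda+\lambda_0'-\lambda_0,\qquad
e'=e_0'+\chi\,(e-e_0),\qquad
\omega'=\Omega(\lambda')+e'.
\]
The pair $(\lambda',\omega')$ depends continuously on $(\lambda,\omega)$ and
equals $(\lambda_0',\omega_0')$ at $(\lambda_0,\omega_0)$. So a small closed
neighborhood of this element in $\mathcal B$ is sent to a compact set of
formal structures.

Condition (iii) holds because $\lambda'-\lambda=\lambda_0'-\lambda_0$. The
defect $e'$ vanishes on $Q_{3/2}$. On $A_\rho(\lambda,\omega)\subset A_0$, the
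forms $e$, $e_0$, $e_0'$ and $\lambda_0'-\lambda_0$ all vanish, and this
proves (ii). Outside $Q_2$ we have $\lambda'=\lambda$ and $e'=e$. If
$\sigma_t$ is the homotopy from $\omega_0$ to $\omega_0'$ then, for a small
enough neighborhood,
\[
\sigma_t+(1-t)(\omega-\omega_0)+t(\omega'-\omega_0')
\]
is a homotopy from $\omega$ to $\omega'$ as required in (i).

Finally, if $\lambda_0=0$ then $e_0=\omega_0$ vanishes nowhere, so $A_0$ is
empty. We can then choose $\ker(dz+\lambda_0')$ with an overtwisted disk in the
interior of $Q_1$. By Gray's argument applied near this disk, all contact
structures on $Q_1$ which are sufficiently $C^\infty$--close to it also have
one.
\end{proof}

\subsection{Thin boxes}

\begin{proof}[Proof of Theorem~\ref{thm:foliations}]
A contact structure close to $\F$ is isomorphic to $T\F$ as a vector bundle,
so the condition is necessary. Conversely, let $\omega$ be a symplectic form
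on $T\F$ and let $X$ be a vector field positively transverse to $\F$.

\step{1}
We first set up the boxes. Choose finitely many charts $f_1,\dots,f_r$ of $V$,
defined on a neighborhood of $Q_3$, in which $\F=\ker dz$ and $X$ is a positive
multiple of $\partial_z$, and such that the sets $f_i(Q_1)$ cover $V$. The
changes of charts are locally of the form $(x,z)\mapsto(a(x),b(z))$ with
$b'>0$. For $0<h\le1/2$ and each integer $j$ with $|jh|\le1$, consider the
\emph{box}
\[
f_{ij}^h\colon Q_3\to V,\qquad f_{ij}^h(x,z)=f_i\bigl(x,h(j+z)\bigr).
\]
For each $h$, the images of $Q_1$ by the boxes cover $V$. The changes of
coordinates between boxes with the same $h$ are locally of the form
\[
(x,z)\mapsto\bigl(a(x),\ h^{-1}b(h(j+z))-j'\bigr).
\]
Their derivatives of any given positive order are bounded independently of
$h$. We give the box $f_{ij}^h$ the color $(i,j\bmod7)$ and number the colors
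from $1$ to $m=7r$. Distinct boxes of the same color have disjoint images.

Call formal structure on $V$ a hyperplane field transverse to $X$ together
with a symplectic form on $TV/\R X$ which takes its values in $\R X$. In each
box, trivializing $\R X$ by $\partial_z$, it becomes a formal structure on
$Q_3$. Under a change of coordinates $(a(x),b(z))$, the two forms and the
defect are transported by this map and multiplied by $b'$. It follows that
changes of coordinates between boxes preserve boundedness, uniformly in $h$.
Since they preserve the direction of $\partial_z$, they multiply
$\|\cdot\|_z$ by at most a constant $C$ which depends only on the charts $f_i$.

A family of formal structures on $V$ indexed by $h$ will be called bounded if
the expressions of the $h$--th structure in the boxes $f_{ij}^h$, for all $h$,
$i$ and $j$, form a bounded set. We start with the family
$(T\F,\ h\,\omega\otimes X)$, where $T\F$ is identified with $TV/\R X$. If
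$X=w_i\,\partial_z$ in the chart $f_i$ then $hX=w_i(x,h(j+z))\,\partial_z$ in
the box $f_{ij}^h$. So this family is bounded, and it has $\lambda=0$ in every
box.

\step{2}
Fix $\eta>0$. By induction on $k\le m$, we construct a bounded family of
formal structures, homotopic to the initial ones, such that:
\begin{itemize}
\item the defect vanishes on $Q_{1+2^{-k}}$ in every box of color at most $k$;
\item $\|\lambda\|_z\le kC\eta$ in every box;
\item if $k\ge1$, there is an overtwisted disk inside $Q_1$ in every box of
color $1$.
\end{itemize}
The initial family works for $k=0$. Assume that the family is constructed for
some $k<m$. By the bounds on the changes of coordinates, there is
$\rho\in(0,1)$, independent of $h$, with the following property. In any box of
color $k+1$, the set $A_\rho(\lambda,\omega)$ contains all points of $Q_2$
which belong to the cube $Q_{1+2^{-k-1}}$ of a box of color at most $k$.

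Apply Lemma~\ref{lem:uniform} to the bounded set of all expressions of the
family in boxes of color $k+1$, using its last assertion if $k=0$. For each
$h$, the resulting modifications have disjoint supports, so they define a new
formal structure on $V$. The new family is bounded. Its members are homotopic
to the previous ones by (i), since hyperplane fields transverse to $X$ form an
affine space. The first property follows from (ii) and the second one from
(iii). By (ii) again, the hyperplane fields have not changed on the cubes
$Q_1$ of the earlier colors, so the overtwisted disks survive.

\step{3}
For $k=m$ the defect vanishes everywhere. We thus have overtwisted contact
structures $\xi_h$ which are homotopic to $(T\F,\omega)$. In every box,
$\xi_h=\ker(dz+\lambda)$ with
\[
|\lambda|+|\partial_z\lambda|\le mC\eta,\qquad |\partial_x\lambda|\le C_\eta,
\]
where $C_\eta$ may be very large but does not depend on $h$. In the original
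chart $f_i$, on the part covered by $f_{ij}^h$, we have
$\xi_h=\ker(dz+\Lambda)$ with $\Lambda(x,z)=h\,\lambda(x,z/h-j)$. Therefore
\[
|\Lambda|\le h\,mC\eta,\qquad |\partial_z\Lambda|\le mC\eta,\qquad
|\partial_x\Lambda|\le h\,C_\eta
\]
on $Q_1$. The constants $m$ and $C$ depend neither on $\eta$ nor on $h$.
Choosing first $\eta$ and then $h$ small, we make $\xi_h$ as $C^1$--close to
$T\F$ as we wish.
\end{proof}

\begin{rem}
By Theorem~\ref{thm:BEM}~b) and Gray's theorem, all these approximations are
isotopic to each other. The construction gives no control on their second
derivatives, and we do not know whether Theorem~\ref{thm:foliations} holds in
the $C^2$ topology. We also do not know which tight contact structures can
approximate a given foliation in the $C^1$ topology. For the $C^0$ topology,
Theorem~\ref{thm:dense} says that all those in its homotopy class do.
\end{rem}

\section{Transverse contact structures}\label{S:transverse}

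This section is devoted to Theorem~\ref{thm:transverse}. The forms defining a
given cooriented hyperplane field make up a convex set, so we can argue with
forms throughout.

\begin{proof}[Proof of Theorem~\ref{thm:transverse}]
a) A Riemannian metric identifies non-singular $1$--forms with non-singular
vector fields. If $\beta(Y)>0$ then the vector field dual to $\beta$ is
linearly homotopic to $Y$. So the condition says that a contact form $\alpha$
for the given structure is homotopic to a $1$--form $\beta$ with $\beta(X)>0$.
This is clearly necessary. It is sufficient by Theorem~\ref{thm:dense},
because transversality is a $C^0$--open condition.

b) The forms which are positive on $X$ make up a convex set. So the homotopy
fiber is equivalent to the space $\mathcal P$ of paths $(\beta_t)$ of
non-singular $1$--forms such that $\beta_0$ is a contact form and
$\beta_1(X)>0$. The space $\mathcal T$ of transverse contact forms sits in
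$\mathcal P$ as the set of constant paths. We must show that any map of pairs
\[
(D^k,\partial D^k)\to(\mathcal P,\mathcal T),\qquad p\mapsto(\beta_{p,t})_t,
\]
can be deformed into $\mathcal T$. After a homotopy of maps of pairs, we can
assume that $\beta_{p,t}$ is a smooth family, independent of $t$ when $p$ is
near $\partial D^k$ or $t$ is near $0$. Theorem~\ref{thm:lift} gives contact
forms $\alpha_{p,t}$ arbitrarily close to $\beta_{p,t}$, and equal to it when
$t=0$ or $p\in\partial D^k$. For $\tau\in[0,1]$, consider the path
\[
t\mapsto\beta_{p,\tau+(1-\tau)t}+(\alpha_{p,\tau}-\beta_{p,\tau}).
\]
It starts at $\alpha_{p,\tau}$ and, if the approximation is good enough, it
belongs to $\mathcal P$. It is the given path when $\tau=0$ or
$p\in\partial D^k$, and it is constant when $\tau=1$. This is the required
deformation.

c) Let $\beta$ be a $1$--form with $\beta(X)=1$. Any symplectic form on
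$TV/\R X\simeq\ker\beta$ defines an almost contact form, and
Proposition~\ref{prop:close} with $K=V$ proves surjectivity.

Let now $\xi_0$ and $\xi_1$ be overtwisted contact structures transverse to
$X$ which induce homotopic symplectic forms. They are joined by a path
$\gamma$ of almost contact structures transverse to $X$. By
Theorem~\ref{thm:BEM}~b), they are also joined by a path $c$ of contact
structures. Consider the loop $\gamma\cdot c^{-1}$ based at $\xi_0$. The space
of linear almost contact structures inducing a given orientation retracts onto
$SO(2n+1)/U(n)$, which is simply connected. So this loop can be deformed to be
constant on a ball containing an overtwisted disk of $\xi_0$. By the second
part of Theorem~\ref{thm:BEM}~b), it is homotopic to a loop $\ell$ of contact
structures.

The path of contact structures $\ell\cdot c$ is then homotopic to $\gamma$
with fixed endpoints. Such a homotopy provides a path in $\mathcal P$ between
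the points of $\mathcal T$ given by $\xi_0$ and $\xi_1$. By b), they lie in the
same component of $\mathcal T$.
\end{proof}

\section{Geodesible contact structures}\label{S:geodesible}

It remains to deduce Theorem~\ref{thm:geodesible}. We reduce geodesibility to
transversality, then we list the homotopy classes of vector fields on spheres.

\subsection{Riemannian vector fields}

The next lemma goes back to B~Reinhart \cite{Reinhart}, see also
\cite[Section 1]{Massot}. We include a proof valid in all dimensions. Note that
$X$ is Riemannian if and only if there is a non-negative quadratic form $g_0$
on $TV$, with kernel $\R X$, such that $L_Xg_0=0$.

\begin{lem}\label{lem:reinhart}
A cooriented hyperplane field $\xi$ is geodesible if and only if it is
transverse to a Riemannian vector field $X$. If $\xi=\ker\alpha$ with
$\alpha(X)=1$, and $g_0$ is as above, then $\xi$ is totally geodesic for
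$g_0+\alpha^2$.
\end{lem}

\begin{proof}
Let $g$ be any metric, $X$ the positive unit normal of $\xi$,
$\alpha=g(X,\cdot)$ and $g_0=g-\alpha^2$. Along a geodesic $\gamma$, the
function $u=\alpha(\gamma')$ satisfies
\[
u'=\tfrac12(L_Xg)(\gamma',\gamma')
=\tfrac12(L_Xg_0)(\gamma',\gamma')+u\,(L_X\alpha)(\gamma').
\]
If $L_Xg_0=0$, this is a linear equation, so $u$ vanishes identically as soon
as it vanishes once. Conversely, if $\xi$ is totally geodesic, the equation
shows that $L_Xg_0$ vanishes on $\xi$. Since $X$ is in the kernel of $g_0$, it
is also in the kernel of $L_Xg_0$, and so $L_Xg_0=0$.
\end{proof}

\subsection{Spheres}

On the unit sphere of $\C\times\C^n$, consider the vector fields
$X_\pm(z,w)=(\pm iz,iw)$. Each of them is a unit Killing field and generates a
Hopf fibration.

\begin{lem}\label{lem:hopf}
For $n\ge2$, every non-singular vector field on $\Sph^{2n+1}$ is homotopic to
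$X_+$ or to $X_-$.
\end{lem}

\begin{proof}
Let $\xi_0$ be the hyperplane field orthogonal to $X_+$. Stereographic
projection identifies the unit tangent bundle with the fiberwise one-point
compactification of $\xi_0$, the zero section being $-X_+$. By the
Pontryagin--Thom construction, the homotopy class of a generic unit vector
field $Y$ is determined by the cobordism class of the curve $\{Y=-X_+\}$,
equipped with the induced isomorphism from its normal bundle to $\xi_0$.
Trivialize the complex bundle $\xi_0$ over the complement of a point. Then this
curve becomes a framed curve in $\R^{2n+1}$. There are only two cobordism
classes of such curves, since $\pi_{2n+1}(\Sph^{2n})=\Z/2$. The field $X_+$
gives the trivial one.

For $X_-$, the curve is the circle $\Gamma=\{w=0\}$. Along $\Gamma$, both the
normal bundle and $\xi_0$ are equal to $\{0\}\times\C^n$, and the isomorphism
is constant. Constant framings of $\Gamma$ are null-cobordant. Our
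trivialization of $\xi_0$, completed by the position vector, is a frame of
$\C^{n+1}$ defined over a contractible set, so its determinant has degree zero
along $\Gamma$. Hence this trivialization differs from a constant framing by a
loop in $GL_n(\C)$ whose determinant has degree $-1$. This loop generates
$\pi_1(SO(2n))$, so $X_-$ gives the non-trivial class.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:geodesible}]
Geodesibility is invariant under diffeomorphisms, so the first assertion
follows from Lemma~\ref{lem:reinhart} and Theorem~\ref{thm:transverse}~a).

Let $g$ be the round metric on $\Sph^{2n+1}$. By Lemma~\ref{lem:hopf}, any
contact form is homotopic to $\beta=g(X,\cdot)$ with $X=X_+$ or $X=X_-$. By
Theorem~\ref{thm:dense}, the corresponding contact structure is isotopic to
$\ker\alpha$, where $\alpha(X)=1$ and $\alpha$ is arbitrarily $C^0$--close to
$\beta$. By Lemma~\ref{lem:reinhart}, $\ker\alpha$ is totally geodesic for the
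metric $g-\beta^2+\alpha^2$.
\end{proof}

\begin{rem}
In dimension three, transverse contact structures on a Seifert manifold are
fillable because the manifold bounds a symplectic manifold whose form has the
fiber direction as its kernel along the boundary, see
\cite[Section 4.2]{Massot}. In the same way, the symplectic form of the unit
ball of $\C^{n+1}$ is non-degenerate on every hyperplane field transverse to
$X_+$. By Theorem~\ref{thm:transverse}, these include positive overtwisted
contact structures when $n\ge2$. So a useful notion of weak filling in higher
dimensions has to involve $d\alpha$, as the one introduced in \cite{MNW} does.
\end{rem}

\end{document}
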